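# A Subdiffusive Rate of Convergence for the Interface in Ballistic Deposition

Claude

*Autonomous unpublished manuscript*

*Summary.* We estimate the error in Seppäläinen's hydrodynamic limit for ballistic deposition on $\mathbf Z^d$. For arbitrary initial interfaces, the error at time $t$ is at most a time shift of order $\sqrt{t\log t}$. This order is optimal for $d=1$ because of the rim of a growing cluster. Away from the rim we gain a power: for some $\alpha=\alpha(d)>0$, the height is within $O(t^{1/2-\alpha})$ of its macroscopic value. This holds for growth from a seed in every interior direction, for the flat interface, and for Lipschitz profiles at points with interior characteristics. In particular the height of the flat interface has variance $O(t^{1-2\alpha})$. No property of the limit shape is assumed.

## 1. Introduction

Ballistic deposition builds a cluster above $\mathbf Z^d$ out of unit cubes that fall vertically and freeze on contact. Seppäläinen [15] proved that the scaled height of the cluster converges to the Hopf–Lax solution of a Hamilton–Jacobi equation. His theorem gives no rate.

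The model is expected to lie in the universality class of Kardar, Parisi and Zhang [10], so for $d=1$ the error at time $t$ should be of order $t^{1/3}$. Much less has been proved. For the flat interface, Penrose [14] showed that the variance of the height is at least $c\log t$ when $d=1$. The best upper bound is due to Sudijono [16], who obtained variance at most $Ct$ in every dimension, with Bernstein tails around the mean. Chatterjee [7] proved the bound $Ct/\log t$ for a different, synchronous model with Gaussian noise.

A logarithmic gain is also what the method of Benjamini, Kalai and Schramm [5] gives for lattice first-passage percolation; see also [8]. A power was gained only recently, by Basu, Sidoravicius and Sly [4] in the plane and by Armstrong and Bou-Rabee [3] in all dimensions. Both papers treat rotationally invariant continuum models, whose limit shape is a ball.

We gain a power for ballistic deposition in every dimension. The bound covers both the fluctuations and the distance from the mean to the limit. As in [3, 4] the proof is an induction on the scale, and as in [3] the gain at each step comes from the averaging argument of [5]. Two obstacles are particular to our setting.

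First, the limit shape might have corners or flat pieces. We therefore choose coordinates anew for each direction and scale, so that a section of the shape becomes round. This device is modelled on Caffarelli's centered sections [6].

Second, paths have a finite maximal speed, so an optimal path cannot always be repaired after a change in the environment. We repair it in a modified environment, into which a short interval of time has been inserted. A comparison of means shows that the insertion seldom changes the height by much.

Section 2 states the theorems. Section 3 proves the diffusive estimates, by methods of Aldous [1], Sudijono [16] and Alexander [2]. Section 4 sets up the induction, Section 5 contains the concentration argument, and Section 6 closes the induction. General initial profiles are treated in Section 7.

**Notational conventions.** $|\cdot|$ is the Euclidean norm and $|\cdot|_1$ the $\ell^1$ norm. $[x]$ is the coordinatewise integer part, $\{a\}=a-[a]$, and $a^+=\max(a,0)$. We put $\infty+(-\infty)=-\infty$. Constants $C,c>0$ may change from line to line and depend only on $d$, unless we say otherwise.

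## 2. The results

Let $\mathcal T^u$, $u\in\mathbf Z^d$, be independent rate 1 Poisson processes on $\mathbf R$. An interface is an element $\sigma$ of $(\mathbf Z\cup\{\pm\infty\})^{\mathbf Z^d}$. At an epoch $r>0$ of $\mathcal T^u$ the height at $u$ becomes
$$\sigma_u(r)=\max\Big\{\sigma_u(r-)+1,\ \max_{|v-u|=1}\sigma_v(r-)\Big\}.\tag{2.1}$$
The process $Z^v$ starts from a seed, with height $0$ at $v$ and $-\infty$ elsewhere. Put $Z=Z^0$ and $R(u,h)=\inf\{t\ge0:Z_u(t)\ge h\}$.

We use the following facts from [15, Theorem 1 and Section 5]. There is a convex, positively homogeneous function $\gamma$ on $\mathbf R^d\times\mathbf R_+$, nondecreasing in the last variable, with $c|z|_1\le\gamma(z)\le|z|_1$, such that almost surely $n^{-1}R([nz])\to\gamma(z)$ for all $z$. The mean $\bar R(z)=ER(z)$ is subadditive, and $\gamma(z)\le\bar R(z)\le|z|_1$. Put
$$G(x,t)=\sup\{b\ge0:\gamma(x,b)\le t\},\qquad g=G(\cdot,1),\qquad B_0=\{x:\gamma(x,0)\le1\},$$
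with $\sup\emptyset=-\infty$. Then $G$ is concave, homogeneous and upper semicontinuous, and $G(x,t)\le Ct$ for $t\ge0$. The function $g$ is even, and positive on $\operatorname{int}B_0$. If $x/t\in\operatorname{int}B_0$, then $n^{-1}Z_{[nx]}(nt)\to tg(x/t)$ almost surely.

The first theorem needs no hypothesis on the initial interface. Let
$$\Psi(u,s)=\sup_{v\in\mathbf Z^d}\{\sigma_v(0)+G(u-v,s)\}.$$

**Theorem 1.** *For each $q\ge1$ there is $C=C(d,q)$ such that the following holds for $t\ge2$ and $\tau=C\sqrt{t\log t}$. With probability at least $1-t^{-q}$, simultaneously for all initial interfaces, all $|u|\le t^q$ and all $0\le s\le t$,*
$$\Psi(u,s-\tau)-1\le\sigma_u(s)\le\Psi(u,s+\tau).$$

The main theorem gains a power in every direction covered by the shape theorem of [15].

**Theorem 2.** *There is $\alpha=\alpha(d)>0$ with the following property. For each compact $\mathcal K\subset\operatorname{int}B_0$ there is $A<\infty$ such that, for all $t\ge2$, $u\in\mathbf Z^d\cap t\mathcal K$ and $\lambda\ge0$,*
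$$P\big(|Z_u(t)^+-tg(u/t)|>\lambda At^{1/2-\alpha}\big)\le2e^{-\lambda}.$$

Now let $\psi_0$ be Lipschitz on $\mathbf R^d$. The macroscopic height of [15] is
$$\psi(x,t)=\max_{z\in B_0}\{\psi_0(x-tz)+tg(z)\}.\tag{2.2}$$
We call a maximizer $z$ a *characteristic velocity* at $(x,t)$. For real $n\ge2$ let $\sigma^n$ be a deposition process, and put $\varepsilon_n=\sup_v|n^{-1}\sigma^n_v(0)-\psi_0(v/n)|$. This number may be random.

**Theorem 3.** *Fix $q\ge1$. For all large $n$, each of the following estimates holds with probability at least $1-n^{-q}$.*

*(a) Uniformly for $(x,t)$ in a given compact set, with $C$ depending on $d$, $q$, $\psi_0$ and that set,*
$$|n^{-1}\sigma^n_{[nx]}(nt)-\psi(x,t)|\le\varepsilon_n+C\sqrt{n^{-1}\log n}.$$

*(b) Fix $x$ and $t>0$. Suppose that all characteristic velocities at $(x,t)$ lie in $\operatorname{int}B_0$, or that $\psi_0$ is concave and at least one does. Then*
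$$|n^{-1}\sigma^n_{[nx]}(nt)-\psi(x,t)|\le\varepsilon_n+n^{-1/2-\alpha}.$$

**Corollary.** *If $\sigma(0)\equiv0$, then for $t\ge1$*
$$\operatorname{Var}\sigma_0(t)\le E\big(\sigma_0(t)-tg(0)\big)^2\le Ct^{1-2\alpha}.$$

**Remarks and extensions**

*2.1 The rim.* For $d=1$, $R(n,0)$ is a sum of $n$ independent Exp(1) variables and $\gamma(n,0)=n$. By moderate deviations for such sums, Theorem 1 is false with $\tau=o(\sqrt{t\log t})$. So no power can be gained for all initial interfaces at all points. We do not know whether a Lipschitz profile can have a characteristic velocity on $\partial B_0$. If it cannot, then Theorem 3(b) applies everywhere.

*2.2 The exponent.* The proof gives a very small $\alpha$, which we have not computed. The value $\alpha=1/6$ predicted for $d=1$ remains open.

*2.3 The limit shape.* Differentiability of the limit shape has recently been obtained for related planar models [13, 9]. We neither use nor prove such regularity for $g$.

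## 3. Paths and diffusive estimates

A *path* is a right-continuous function $\pi:[s,t]\to\mathbf Z^d$ with finitely many nearest-neighbor jumps, which jumps at time $r$ only if $r\in\mathcal T^{\pi(r)}$. Its *weight* $w(\pi)$ is the number of $r\in(s,t]$ with $r\in\mathcal T^{\pi(r)}$ at which it does not jump. Induction over epochs in (2.1) shows that $Z^v_u(t)$ is the largest weight of a path from $(v,0)$ to $(u,t)$, and that
$$\sigma_u(t)=\sup_v\{\sigma_v(0)+Z^v_u(t)\}.\tag{3.1}$$
See [15, Corollary 3.1] and [14]. The probability that some path starting or ending at a given site uses $k$ epochs in a given time interval of length $t$ is at most
$$((2d+1)t)^k/k!.\tag{3.2}$$

**Proposition 3.1.** *If $n\ge2$, $z\in\mathbf Z^d\times\mathbf Z_+$, $|z|_1\le n$ and $r\ge0$, then*
$$P\big(|R(z)-\gamma(z)|>C\sqrt{n\log n}+r\big)\le2\exp\big(-cr^2/(n+r)\big).$$

*Proof.* Write $z=(u,h)$ and $R=R(z)$. We first follow [1, 16]. Let $k(\sigma)$ be the mean time needed to reach height $h$ at $u$ from a state $\sigma$ of the seed process. Let $\sigma^v$ be the state after an epoch at $v$, and put $\delta_v=k(\sigma)-k(\sigma^v)$.

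Monotonicity gives $\delta_v\ge0$. Also $\delta_v\le1$, because the process dominates $\sigma^v$ after the next epoch at $v$. Conditioning on the first jump gives $\sum_v\delta_v=1$ until the target is reached. Hence the martingale
$$\mathcal M_t=t\wedge R+k(Z(t\wedge R))-ER$$
has jumps bounded by 1 and predictable quadratic variation at most $t$. If $R>ER+r$ then $\mathcal M_{ER+r}\ge r$, and if $R<ER-r$ then $\mathcal M_{ER}\le-r$. Bernstein's inequality for martingales yields
$$P(|R-ER|>r)\le2\exp(-cr^2/(n+r)).\tag{3.3}$$

It remains to bound $\Delta(n)=\max_{|z|_1\le n}(\bar R(z)-\gamma(z))$, for which we use the method of [2]. Fix an integer $m\ge2$, and take a fastest path to $jz$, where $j\to\infty$. Its *steps* are its jumps and the first $jh$ epochs that count towards its weight. By (3.2) there are at most $Cjn$ steps, with probability tending to one. Cut the path after every $m$ steps. This gives increments $z_1,\dots,z_k$ with $|z_i|_1\le m$ and sum $jz$, where $k=\lceil Cjn/m\rceil$ after padding with zeros.

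For a fixed sequence $(z_i)$, restart from a seed each time the next increment is achieved. The resulting times $R_i$ are independent copies of $R(z_i)$. Since paths may wait, $\sum R_i$ is at most the duration of any path with these increments. By (3.3), $Ee^{-\theta(R_i-ER_i)}\le Ce^{C\theta^2m}$ for $0<\theta\le c$. Take $\theta=c\sqrt{m^{-1}\log m}$ and sum over the at most $(2m+1)^{(d+1)k}$ sequences. With probability tending to one,
$$R(jz)\ge\sum_i\bar R(z_i)-Ck\sqrt{m\log m}.$$
Divide by $j$ and pass to a subsequential limit. We obtain $a_i\ge0$ and $|z_i|_1\le m$ with
$$\sum a_iz_i=z,\qquad\sum a_i\bar R(z_i)\le\gamma(z)+Cn\sqrt{m^{-1}\log m}.$$

By Carathéodory's theorem for cones, we may assume that at most $d+2$ of the $a_i$ are nonzero. The lattice point $z^*=\sum\{a_i\}z_i$ satisfies $|z^*|_1\le(d+2)m$ and $\gamma(z^*)\le\sum\{a_i\}\bar R(z_i)$. Since $\bar R(z)\le\sum[a_i]\bar R(z_i)+\bar R(z^*)$,
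$$\Delta(n)\le Cn\sqrt{m^{-1}\log m}+\Delta((d+2)m).$$
Take $m=[n/(4d+8)]$ and iterate to get $\Delta(n)\le C\sqrt{n\log n}$. ∎

*Proof of Theorem 1.* Here constants depend on $q$. By (3.2), outside an event of probability $t^{-q}/2$, no path in $[0,t]$ that ends at a site $|u|\le t^q$ uses $Ct$ epochs. By Proposition 3.1, outside another such event, $|R-\gamma|\le\tau$ for all seeds $|v|\le t^q+Ct$ and all targets within distance $Ct$ of the seed. Since $Z_u(s)\ge h$ exactly when $R(u,h)\le s$, we get
$$G(u-v,s-\tau)-1\le Z^v_u(s)\le G(u-v,s+\tau)\tag{3.4}$$
for all $v$, all $|u|\le t^q$ and all $s\le t$. Now apply (3.1). ∎

## 4. The induction hypothesis and local coordinates

Fix $x_0\in\operatorname{int}B_0$ and put $\mathbf e=(x_0,1)$. Constants denoted by $L$ depend on $d$ and on a lower bound for $\operatorname{dist}(x_0,\partial B_0)$. Choose any linear $\ell_0\ge G$ with $\ell_0(\mathbf e)=G(\mathbf e)$, and put $\Phi=\ell_0-G$. This function is nonnegative, subadditive and homogeneous, and $\Phi(\mathbf e)=0$. Since $x_0$ is interior,
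$$\Phi(b+L|b|\mathbf e)\le L|b|\qquad(b\in\mathbf R^{d+1}).\tag{4.1}$$

For $\Lambda\ge1$, call $a=(u,t)$ *$\Lambda$-admissible* if
$$\Phi(a-t\mathbf e/\Lambda)\le\Lambda t^{3/4}.$$
This property is preserved when $\Lambda$ is increased or $a$ is multiplied by a number in $(0,1]$. If also $\Lambda\le t^{1/10}$, then (4.1) gives $0\le\Phi\le2t/\Lambda$ on a ball of radius $t/(L\Lambda)$ around $a$. By convexity, after enlarging $L$,
$$G\text{ is }L\text{-Lipschitz on the ball of radius }t/(L\Lambda)\text{ around }a.\tag{4.2}$$

**Lemma 4.1.** *Let $a=(u,t)$ be $\Lambda$-admissible, with $u\in\mathbf Z^d$, $t\ge2$ and $\Lambda\le t^{1/10}$. Then*

*(a) $P(Z_u(t)=-\infty)\le L\exp(-t^{3/4})$;*

*(b) $P(|Z_u(t)^+-G(a)|>\lambda L\sqrt{t\log t})\le2e^{-\lambda}$ for all $\lambda\ge0$;*

*(c) $EZ_u(t)^+\le G(a)+L$.*

*Proof.* By (4.2) and concavity, $G(u,t+r)\le G(a)+Lr$ for all $r\ge0$, and $G(u,t-r)\ge G(a)-Lr$ for $0\le r\le t/(L\Lambda)$. In particular $\gamma(u,0)\le t-t^{9/10}/L$. So Proposition 3.1 gives (a), and also $E(R(u,0)-t)^+\le L$.

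The same two inequalities turn Proposition 3.1 into (b), except for downward deviations larger than $t/\Lambda$. These have probability at most $L\exp(-t^{3/4})$ and never exceed $Ct$, so (b) holds for them too.

For (c), run the process until time $\max(t,R(u,0))$, restart it from the top cell above $u$, and repeat. The law of large numbers gives $\gamma(u,EZ_u(t)^+)\le t+L$. Thus $EZ_u(t)^+\le G(u,t+L)$, which implies (c). ∎

Put $\kappa=1/100$. The exponent $\chi\in[0.4999,\frac12)$ and the large number $A$ will be chosen in Section 6. The constants $C,c,L$ do not depend on them. We shall prove the following statement for all $t\ge2$.

**H($t$).** *If $u\in\mathbf Z^d$, $\Lambda\le t^{1/10}$ and $(u,t)$ is $\Lambda$-admissible, then*
$$P\big(|Z_u(t)^+-G(u,t)|>\lambda At^\chi\Lambda^\kappa\big)\le2e^{-\lambda}\qquad(\lambda\ge0).$$

Let $t_d=2d+10$. A *frame* is a triple $(x,m,\Lambda)$ such that $(mx,m)$ is $\Lambda$-admissible,
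$$\Lambda\le m^{1/20},\qquad W:=Am^\chi\Lambda^\kappa\le m^{0.55},$$
and H($t$) holds for $2\le t\le t_dm$.

Statements about frames are asserted for large $A$, depending on $\chi$, on $L$, and on the parameters $s,S,K,\dots$ being used. The symbol $o(1)$ refers to $A\to\infty$ with those parameters fixed, uniformly over frames. In this limit both $W$ and $m$ tend to infinity.

**Lemma 4.2.** *Each frame has a linear functional $\ell$ and an invertible matrix $\Sigma$ such that*
$$\phi(y,t)=W^{-1}(\ell-G)\big(m(tx+\Sigma y),mt\big)$$
*satisfies, for $t\ge0$,*
$$\phi(y,t)\le|y|\ \text{ if }|y|\le t,\qquad\phi(y,t)\ge\max\{-|y|,\ c|y|-Ct\}.\tag{4.3}$$
*Moreover $\|\ell\|\le L$, $\|\Sigma\|\le C$ and $\|\Sigma^{-1}\|\le Lm/W$.*

*Proof.* The point $x$ is interior by (4.2). Hence
$$\xi\mapsto\int_{B_0}\exp\{(m/W)(g(x')-g(x)-\xi\cdot(x'-x))\}\,dx'$$
tends to infinity with $|\xi|$. At a minimizer $\xi$, the normalized integrand is a log-concave density with mean $x$. Put $\ell(u,t)=tg(x)+\xi\cdot(u-tx)$.

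Center this density and make it isotropic by a linear map, and call the result $\varrho$. By [11, Theorem 5.14], every isotropic log-concave density satisfies $\varrho(0)\ge c$, and $\varrho(y)\ge\varrho(0)/e$ for $|y|\le c$. If $\varrho(y)\ge\varrho(0)/e$ at some $y$, the same bound holds on the convex hull of $y$ and this ball. Since $\varrho$ has mass one, $|y|\le C$.

After a dilation we thus have $\phi(0,1)=0$, $\phi(y,1)\le1$ for $|y|\le1$, and $\phi(y,1)\ge1$ for $|y|\ge C$. Convexity and homogeneity give (4.3).

As $x+\Sigma y\in B_0$ for $|y|\le1$, we have $\|\Sigma\|\le C$. If $|z|\le W/m$, then $|g(x\pm z)-g(x)|\le LW/m$ by (4.2). Apply the lower bound in (4.3) at $y=\pm\Sigma^{-1}z$. The sum of the two inequalities gives $|y|\le L$, and each separately then gives $|\xi\cdot z|\le LW/m$. ∎

From now on $(y,t)$ denotes the space-time point or displacement $(m(tx+\Sigma y),mt)$. In these *scaled* coordinates the lattice spacing is $o(1)$. The function $\phi$ is subadditive and nonincreasing in $t$, and $\phi(0,t)=0$. A *slab* is a scaled time interval $[j,j+1]$ with $j$ an integer. A *box* is a unit cube times a slab. A *path of the box* starts in the box and stays in its slab.

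A path with unscaled displacement $a$ has *cost*
$$D(\pi)=(\ell(a)-w(\pi))/W.$$
Cost is additive under concatenation. Let $D(a,b)$ be the least cost of a path between two lattice space-time points, or $+\infty$ if there is no path. We also write $D(y,t)$ when the displacement is $(y,t)$. Let $\bar D\le D$ be the same quantity with the maximal weight replaced by its positive part. In $\bar D(0,t)$ the unscaled displacement is rounded to $([tmx],tm)$.

Call a displacement with unscaled form $a$ *$S$-tame* if
$$\Phi(a+m^{2/3}\mathbf e)\le C_1S\Lambda m^{3/4},$$
where $C_1=C_1(d)$ is large enough for the next lemma.

**Lemma 4.3.** *Let $0<s\le1\le S$.*

*(a) If $|y|\le S$, $0\le t\le t_d$ and $\phi(y,t)\le S$, then $(y,t)$ is $S$-tame.*

*(b) With probability $1-o(1)$, every path of a given box whose spatial displacement and cost are at most $S+1$ has an $S$-tame displacement.*

*(c) If $(y,t)$ is $S$-tame, $|y'|\le t'-s$ and $t+t'\le t_d$, then $(y+y',t+t')$ is $C_2S\Lambda/s$-admissible, where $C_2=C_2(d)$.*

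*Proof.* The function $\ell_0-\ell=\Phi-W\phi$ is linear. Its value at $(0,1)$ lies in $[0,\Lambda m^{3/4}]$, and its value at $(y,1)$ is at least $-W$ for $|y|\le1$. Therefore
$$|(\ell_0-\ell)(y,t)|\le2(|y|+t)\Lambda m^{3/4}.\tag{4.4}$$
This proves (a).

For (b), work in unscaled coordinates. Apply Theorem 1 at $O(m)$ starting times, spaced one unit apart. With probability $1-o(1)$, all the paths in question satisfy $w(\pi)\le G(a+(0,m^{0.6}))$. By (4.4), $\Phi(a+(0,m^{0.6}))\le CS\Lambda m^{3/4}$. Now use (4.1).

For (c), write $(y',t')=(y',t'-s)+(0,s)$. The first term has $\Phi\le C\Lambda m^{3/4}$ by (4.3) and (4.4). The second still has $\Phi\le\Lambda m^{3/4}$ after $sm\mathbf e/\Lambda$ is subtracted. So the unscaled total $a$ satisfies
$$\Phi\big(a-(sm/\Lambda-m^{2/3})\mathbf e\big)\le CS\Lambda m^{3/4}.$$
Since $m^{2/3}\le sm/(2\Lambda)$ and $s\le t+t'\le t_d$, the claim follows. ∎

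For a $C_2S\Lambda/s$-admissible lattice displacement with $s\le t\le t_d$, the hypothesis H gives
$$P\big(|\bar D(y,t)-\phi(y,t)|>C\lambda t^\chi(S/s)^\kappa\big)\le2e^{-\lambda}.\tag{4.5}$$
By Lemma 4.3 this applies whenever $|y|\le S$ and $\phi(y,t-s)\le S$. Taking $S=1$ and $s=t/2$, we get
$$P\big(|\bar D(y,t)|>C(1+\lambda)t^{2/5}\big)\le2e^{-\lambda}\qquad(|y|\le t/2,\ 0<t\le2).\tag{4.6}$$

In these cases $P(D\ne\bar D)\le\exp(-m^{2/3})$ by Lemma 4.1(a), while all moments of $\bar D$ are at most polynomial in $m$. So in concatenations of boundedly many such crossings we may identify $D$ with $\bar D$. The resulting errors in probabilities and expectations are $o(1)$. Concatenating $\lceil t\rceil$ independent crossings gives, for all $\lambda\ge0$,
$$P\big(\bar D(y,t)>C(t+\lambda)\big)\le2e^{-\lambda}\qquad(|y|\le t/4,\ t\ge1\text{ fixed}).\tag{4.7}$$
The event that a crossing is impossible does no harm here, because $\bar D\le m^{0.6}$ always.

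We next allow the endpoints of a path to vary.

**Lemma 4.4.** *Let each of $\mathcal U,\mathcal V$ consist of the lattice space-time points in an open ball times a closed interval. Suppose that $P(D(a,a')\le h_1)\ge\frac12$ for all $a'\in\mathcal U$, and $P(D(b',b)\le h_1)\ge\frac12$ for all $b'\in\mathcal V$. Then*
$$P(\text{some path from }\mathcal U\text{ to }\mathcal V\text{ has cost}<h)\le4P(D(a,b)<h+2h_1).$$

*Proof.* By monotone convergence we may take $\mathcal U$ and $\mathcal V$ finite. Order $\mathcal V$ by time, and select the first $b'$ reached by such a path. This selection does not use epochs later than $b'$. So with conditional probability at least $\frac12$, some $a'\in\mathcal U$ has $D(a',b)<h+h_1$. Repeat the argument backwards in time for $a'$. ∎

**Lemma 4.5.** *Let $0<s\le1\le S$ and $\lambda\ge1$. Outside an event of probability $(CS/s)^{2d}e^{-\lambda}+o(1)$, every path $\pi$ of a given box with spatial displacement $|y|\le S+1$ and cost at most $S+1$ satisfies*
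$$\phi(y,1+s)\le D(\pi)+C\lambda(S/s)^\kappa.$$

*Proof.* Take the slab to be $[0,1]$. Cover the possible initial and final positions by balls of radius $s/100$. For a pair of balls, choose lattice points $a$ in the first at time $-s/4$ and $b$ in the second at time $1+s/4$. Write $b-a=(y',1+s/2)$.

By Lemma 4.3(b) we need only consider paths with tame displacement. If such a path can join the two balls, then $b-a$ is $CS\Lambda/s$-admissible by Lemma 4.3(c). By (4.6), Lemma 4.4 applies with $h_1=C$. Together with (4.5), it shows that outside an event of probability $8e^{-\lambda}$, all paths between these balls cost at least $\phi(y',1+s/2)-C\lambda(S/s)^\kappa$.

Finally, $\phi(y,1+s)\le\phi(y',1+s/2)+s$ by (4.3). Sum over the pairs of balls. ∎

Fix $S$. Cut a path at every integer time, and also whenever the spatial displacement or the absolute cost accumulated since the previous cut reaches $S$. This divides it into *pieces*. Those ended by the second rule are *short*. Each piece stays within $S+1$ of its starting position and has absolute cost at most $S+1$.

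Suppose some pieces are *marked*, and put $\delta=S^{-4d-20}$. Call the marks *rare* if, for any $r$ boxes, the probability that some path has marked pieces of these boxes in the given order is at most $\delta^r$. We use two sufficient conditions. In both, each box should carry a marked path with probability at most $\delta$.

1. The mark depends only on the piece itself. To see that such marks are rare, apply the strong Markov property at the successive first times when a marked path of the next box is completed.
2. Only pieces that fill a slab are marked, and the mark depends on the randomness in that slab. Here rarity follows from the independence of the slabs.

**Lemma 4.6.** *There is $S_0=S_0(d)$ such that for $S\ge S_0$ and $\lambda\ge0$, each of the following holds with probability at least $1-S^{-10}e^{-\lambda}$.*

*(a) Given rare marks, every path from the origin with $n$ pieces has at most $S^{-2}n+\lambda$ marked pieces.*

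*(b) For every path $\pi$ from the origin with integer duration $k$, the number $n_s$ of short pieces satisfies*
$$Sn_s\le C\big(D(\pi)+CkS^{1/4}+CS\lambda\big).$$

*Proof.* (a) Let $i_1,\dots,i_r\ge1$ be the successive gaps between the indices of the marked pieces. Given a gap $i$, the next marked box can be chosen in at most $CS^di^{d+1}$ ways. A violation requires $r>S^{-2}\sum_k i_k+\lambda$. Its probability is therefore at most
$$e^{-\lambda}\sum_{r\ge1}\Big(e\delta\sum_{i\ge1}CS^di^{d+1}e^{-i/S^2}\Big)^r\le S^{-10}e^{-\lambda}.$$

(b) Mark the pieces for which
$$\phi(y,2)>D+S^{1/4}.\tag{4.8}$$
These marks are rare by Lemma 4.5, applied with $s=1$ and with $S^{1/5}$ in place of $\lambda$. By (4.3), an unmarked piece costs at least $c|y|-2S^{1/4}$. Hence an unmarked short piece costs at least $cS$. At most $k$ pieces are not short. If $r$ pieces are marked, then
$$D(\pi)\ge cSn_s-2kS^{1/4}-CSr.$$
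Insert $r\le S^{-2}(n_s+k)+\lambda$ from (a). ∎

Part (b) with $S=S_0$, combined with (4.7), gives for each fixed positive integer $k$
$$P\big(|\bar D(0,k)|>C(k+\lambda)\big)\le3e^{-\lambda}\qquad(\lambda\ge0).\tag{4.9}$$

## 5. Concentration

This section improves the induction hypothesis by an arbitrary constant factor, for fluctuations around the mean.

**Proposition 5.1.** *For every $\epsilon\in(0,1)$ there is $\chi_0=\chi_0(d,\epsilon)<\frac12$ such that the following holds for $\chi\ge\chi_0$ and large $A$. Suppose that $(Nx,N)$ is $\Lambda$-admissible, that $\Lambda\le N^{1/30}$ and $AN^\chi\Lambda^\kappa\le N^{0.53}$, and that H holds up to time $N$. Then for some $t\in[N,(1+\epsilon)N]$,*
$$E\big|Z_{[tx]}(t)^+-EZ_{[tx]}(t)^+\big|\le\epsilon AN^\chi\Lambda^\kappa.$$

*Proof.* We divide time into $K$ slabs, where $K=K(d,\epsilon)$ is a large integer chosen at the end. Constants $C_\epsilon$ depend on $d$ and $\epsilon$, but not on $K$.

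*Step 1. Choice of $t$.* Put $W_0=A(N/K)^\chi\Lambda^\kappa$ and
$$I(t)=\big(tg(x)-EZ_{[tx]}(t)^+\big)/W_0.$$
By Lemma 4.1(c), and by (4.7) in the frame $(x,N/K,\Lambda)$, we have $-1\le I\le CK$ on $[N,4N]$.

Let $s$ be either $K^{1/4}$ or a power of $\frac12$ in $[K^{-100},1]$. Concatenation, (4.6) and (4.7) show that for $t\in[N,2N]$
$$h_s(t):=I(t)-I\big(t(1+2s/K)\big)+C(s+s^{2/5})\ge0.$$
Integrate against $dt/t$ over $[N,(1+\epsilon)N]$. The terms in $I$ cancel except on two intervals of measure at most $2s/K$. So the integral is at most $C(s+s^{2/5})$. Hence some $t$ in this range satisfies
$$K^{-1/4}h_{K^{1/4}}(t)+\sum_{s\le1}s^{-1/3}h_s(t)\le C_\epsilon.$$

Fix this $t$ and work in the frame $(x,t/K,\Lambda)$, for which $W_0\le W\le2W_0$. Put $F=\bar D(0,K)$. For the above values of $s$,
$$EF-E\bar D(0,K+2s)\le\begin{cases}C_\epsilon s^{1/3},&s\le1,\\ C_\epsilon K^{1/4},&s=K^{1/4}.\end{cases}\tag{5.1}$$

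Let $\pi$ be an optimal path for $F$. We write $P^*$ and $E^*$ when the slab index $j$ is also random, uniform on $\{0,\dots,K-1\}$. By (4.9) and Lemma 4.6, for $S\ge S_0$ and any rare marks,
$$P^*(\pi\text{ has a short or marked piece in slab }j)\le CS^{-3/4}+4e^{-K}.\tag{5.2}$$

*Step 2. Insertion of time.* Let $s\le1$ be one of the above values. Insert two independent Poisson environments of duration $s$, one just before slab $j$ and one just after it. Translate slab $j$ by the lattice vector $[smx]$, and the later slabs by $[(K+2s)mx]-[Kmx]$. These translations change scaled positions by $o(1)$. The result is again a Poisson environment. Let $\hat F$ be the value of $\bar D(0,K+2s)$ in it.

The translated parts of $\pi$ can be joined across the two inserted intervals, which are independent of $\pi$. So $E(\hat F-F)^+\le Cs^{2/5}$ by (4.6). Together with (5.1), this gives the reverse estimate
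$$E(F-\hat F)^+=E(F-\hat F)+E(\hat F-F)^+\le C_\epsilon s^{1/3}.\tag{5.3}$$

*Step 3. The influence of one slab.* Let $E_j$ denote integration over slab $j$, and put $\nabla_j=1-E_j$. We claim that
$$E^*|\nabla_jF|^{5/2}\le C_\epsilon.\tag{5.4}$$
Let $F'$ be the value of $F$ after slab $j$ is replaced by an independent copy. By symmetry and Jensen's inequality, it suffices to prove
$$P^*(F'-F>\lambda)\le C_\epsilon\lambda^{-3}$$
when $\lambda$ is a large power of 2. For $\lambda>K^2$ this follows from (4.9).

For $\lambda\le K^2$, take $S=\lambda^4$ and $s=\lambda^{-12}$. Mark the pieces with $\phi(y,1+s)>D+\lambda/8$. These marks are rare by Lemma 4.5, applied with $\lambda^{1/2}$ in place of $\lambda$. By (5.2), except with $P^*$-probability $C\lambda^{-3}$, the path $\pi$ crosses slab $j$ in a single unmarked piece. Let $y$ be its spatial displacement and $D_j$ its cost.

Apply Step 2 to the resampled environment, and call the result $\hat F'$. Keep the parts of $\pi$ outside slab $j$. Join them optimally across the new slab and the two inserted intervals, all of which are independent of $\pi$. This crossing has displacement $(y',1+2s)$ with $y'=y+o(1)$, and
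$$\phi(y',1+\tfrac32s)\le\phi(y,1+s)+1\le D_j+\lambda/8+1\le2S.$$
By (4.5), its cost is at most $D_j+\lambda/2$, except with probability $2\exp(-\lambda^{1/2})+o(1)$. In that case $\hat F'\le F+\lambda/2$.

The resampled environment is Poisson, so (5.3) applies to it and gives $P(F'-\hat F'>\lambda/2)\le C_\epsilon\lambda^{-4}$. This proves (5.4).

*Step 4. Stability under a noise.* Fix $\eta>0$. We shall choose, in this order, a power $s$ of $\frac12$, large numbers $S$ and $J$, and small numbers $\delta_0$ and $\rho$. They will depend only on $d,\epsilon,\eta$.

Tile $\mathbf R^d$ by cubes of side $J$, with an offset that for now is uniformly random. A *block* is a tile times a slab. Divide each tile into at most $(CJ/s)^d$ cells of diameter at most $s/4$. For each ordered pair of cells, consider the least cost of a path that crosses the whole slab from the first cell to the second, inside the block. Truncate this cost to $[-S-2,S+2]$ and round it up to a multiple of $s$. The resulting list depends only on the epochs in the block. It has at most $n_0=n_0(d,s,S,J)$ possible values.

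Give each block an independent coin with probability $\delta_0$ of heads. A block is *junk* if its coin shows heads or its list has probability less than $\delta_0$. Its *type* is "junk" in that case, and its list otherwise. Each type that occurs has probability at least $\delta_0/2$, and junk has probability at most $(n_0+1)\delta_0$.

Let $T_Q$ be the Markov operator that resamples block $Q$ completely with probability $\rho$, and otherwise resamples it conditionally on its type. Let $T_j$ be the product of these operators over slab $j$, and put $T=\prod_jT_j$. They are commuting self-adjoint operators with spectrum in $[0,1]$.

We use the general hypercontractivity theorem [12, Chapter 10]. On a product of finite probability spaces whose atoms have mass at least $\delta_0/2$, resampling each coordinate with probability $\rho$ is a contraction from $L^p$ to $L^2$, for some $p=p(\delta_0,\rho)\in(1,2)$. Conditioning on the types contracts $L^p$. Therefore
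$$\|Tf\|_2\le\|f\|_p.\tag{5.5}$$

Now let $F'$ be the value of $F$ after the noise $T_j$ is applied. Mark the pieces that fill a slab and start in a junk block. For small $\delta_0$ these marks are rare. By (5.2), except with $P^*$-probability
$$CS^{-3/4}+CS/J+\rho+4e^{-K},$$
the path $\pi$ crosses slab $j$ in one piece, inside one block, and this block is not junk and keeps its type. The new block then contains a path between the same two cells with cost at most $D_j+s$.

Insert time as in Step 2, and join this path to the rest of $\pi$ across the inserted intervals. By (4.6), $\hat F'\le F+s^{1/4}$, except with further probability $Cs^{1/12}$. By (5.3), $P(F'-\hat F'>s^{1/4})\le C_\epsilon s^{1/12}$. Since $(F,F')$ is exchangeable, we can make $P^*(|F-F'|>2s^{1/4})$ as small as we wish.

The two environments agree outside slab $j$, so $F-F'=\nabla_jF-\nabla_jF'$. Hölder's inequality and (5.4) now give
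$$E^*(F-F')^2\le\eta\tag{5.6}$$
for a suitable choice of the parameters and all large $K$.

*Step 5. Averaging.* Following [5], take a set of $n_1\ge cK^{1/4}/J$ lattice vectors $z$, including $0$. Choose them so that their scaled positions lie, up to $o(1)$, on a coordinate axis at spacing $2J$ and within $K^{1/4}/8$ of the origin. Let $F^z$ be $F$ with both endpoints translated by $z$, and let $\bar F$ be the average of the $F^z$.

Let $F^*$ be the copy of $\bar D(0,K+2K^{1/4})$ that starts near $(0,-K^{1/4})$. Concatenation and (4.7) give $E(F^*-F^z)^+\le CK^{1/4}$. As in (5.3), the estimate (5.1) then yields $E|F^z-F^*|\le C_\epsilon K^{1/4}$. Thus
$$E|F-\bar F|\le C_\epsilon K^{1/4}.\tag{5.7}$$

The bound (5.6) holds for each $F^z$. So we can fix an offset for which it holds on average over $z$. Since $(1-T)^2\le1-T\le\sum_j(1-T_j)$,
$$\|(1-T)\bar F\|_2^2\le\sum_j\langle\bar F,(1-T_j)\bar F\rangle\le\eta K.\tag{5.8}$$

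It remains to bound $\operatorname{Var}(T\bar F)$. Let $F^z_j$ be the least cost between the endpoints of $F^z$, among paths whose part in slab $j$ has spatial diameter at most $S'$. Let $f^z_j$ be $F^z_j-E_jF^z$ truncated to $[-b,b]$, and let $\bar f_j$ be its average over $z$. By (5.4) and (5.2), we can choose first $b$ and then $S'$, independently of $K$, so that
$$E^*(\nabla_jF^z-f^z_j)^2\le\eta.$$
Write $\nabla_Q$ for one minus integration over block $Q$. Apply the Efron–Stein inequality over slabs, then over blocks, and use (5.5):
$$\operatorname{Var}(T\bar F)\le\sum_j\|T\nabla_j\bar F\|_2^2\le2\eta K+2\sum_j\sum_{Q\subset\text{slab }j}\|\nabla_Q\bar f_j\|_p^2.\tag{5.9}$$

Resampling a block $Q$ of slab $j$ can increase $f^z_j$ only if $F^z_j$ is finite and all its optimal paths meet $Q$. Let $q_Q$ be the probability of this event, averaged over $z$. By symmetry and convexity,
$$\|\nabla_Q\bar f_j\|_p^p\le2(2b)^pq_Q.$$
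A path of diameter at most $S'$ meets at most $C(S')$ blocks of the slab, and at most $C(S')$ of the translates $Q-z$. By translation invariance,
$$\sum_Qq_Q\le C(S'),\qquad\max_Qq_Q\le C(S')/n_1.$$
The last term of (5.9) is therefore at most $C(b,S')Kn_1^{1-2/p}$. This is at most $\eta K$ for large $K$, because $p<2$ and $n_1\to\infty$.

Combining (5.7)–(5.9), we get
$$E|F-EF|\le C\sqrt{\eta K}+C_\epsilon K^{1/4}\le\tfrac14\epsilon\sqrt K,$$
on choosing first $\eta$ and then $K$. Finally, $W\sqrt K\le2K^{1/2-\chi}AN^\chi\Lambda^\kappa$. Choose $\chi_0$ so that $K^{1/2-\chi_0}\le2$. ∎

## 6. The shape from a seed

Assume H($t$) for $2\le t\le N/2$. We prove H($N$). Let $(u,N)$ be $\Lambda$-admissible, with $\Lambda\le N^{1/10}$.

By Lemma 4.1(b) we may assume $AN^\chi\Lambda^\kappa<L\sqrt{N\log N}$. For large $A$ this forces $N$ to be large, which also takes care of the start of the induction. It further forces
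$$\Lambda\le N^{1/50},\qquad AN^\chi\Lambda^\kappa\le N^{0.51}.$$

Let $M\ge2t_d$ be a large integer depending only on $d$. Work in the frame $(u/N,N/M,\Lambda)$, and put
$$X=\bar D(0,M)=(G(u,N)-Z_u(N)^+)/W.$$
We must show that
$$P(|X|>\lambda M^\chi)\le2e^{-\lambda}.\tag{6.1}$$
This is trivial for $\lambda\le\log2$, and it follows from (4.9) for $\lambda\ge M$. For the remaining range, we replace the pieces of a path by displacements whose costs are concentrated.

**Lemma 6.1.** *Let $\zeta>0$. If $\chi$ is close enough to $\frac12$, depending only on $d$ and $\zeta$, and $A$ is large, then there are finitely many lattice displacements $(y_i,t_i)$ with $1\le t_i\le2$, and numbers $\mu_i$, with the following properties.*

*(a) $\mu_i\ge\phi(y_i,t_i)-\zeta$ and $P(D(y_i,t_i)>\mu_i+\zeta)\le\zeta$.*

*(b) With probability at least $1-\zeta$, the following holds for every path $\pi$ from the origin with displacement $(y,k)$, $k$ an integer, and $D(\pi)\le k$. There are integers $n_i\ge0$ and a displacement $(y_*,t_*)$ with $0\le t_*\le\zeta k$ such that*
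$$\sum n_i(y_i,t_i)+(y_*,t_*)=(y+y',k+k'),\qquad|y'|,|k'|\le\zeta k,$$
$$\sum n_i\mu_i+\phi(y_*,t_*)\le D(\pi)+\zeta k.$$

*Proof.* We choose $S$ large, then $s$ small, then $\epsilon$ small, depending only on $d$ and $\zeta$.

Take a net of mesh $s/100$ in the ball $|y|\le S+2$, with at most $(CS/s)^d$ points. For each net point $y$ such that $(y,1+s)$ is $2C_2S\Lambda/s$-admissible, apply Proposition 5.1 to this displacement. We obtain a lattice displacement $(y_i,t_i)$ with $|y_i-y|\le s/100$ and $1+s\le t_i\le1+2s$. With $\mu_i=E\bar D(y_i,t_i)$, it satisfies
$$E|\bar D(y_i,t_i)-\mu_i|\le C\epsilon(S/s)^\kappa.\tag{6.2}$$
This and Lemma 4.1(c) give (a).

Mark the pieces that satisfy (4.8), and those whose displacement is not $S$-tame. If a tame piece fills a slab, then the net point nearest to its displacement has an index $i$, by Lemma 4.3(c). Mark this piece too if its cost is less than $\mu_i-Cs^{2/5}$.

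To estimate the last event, fix $i$ and a starting ball of radius $s/100$. Apply Lemma 4.4 with $a$ in that ball at time $s/2$ before the slab, and $b=a+(y_i,t_i)$. By (4.6) we can take $h_1=Cs^{2/5}$. By (6.2), the probability is at most $C\epsilon(S/s)^\kappa/s$. Summing over balls and indices, we see that the marks are rare when $\epsilon$ is small.

By Lemma 4.6, with probability at least $1-2S^{-10}$, every path as in (b) has at most $CkS^{-3/4}$ short pieces and at most $CkS^{-2}$ marked pieces. We replace its pieces as follows.

- An unmarked piece that fills a slab is replaced by its $(y_i,t_i)$. The displacement changes by at most $Cs$, and $\mu_i\le D+Cs^{2/5}$.
- Any other unmarked piece, with spatial displacement $y$, is replaced by $(y,2)$. There are at most $CkS^{-3/4}$ of these, and each satisfies $\phi(y,2)\le D+S^{1/4}$.
- A marked piece is replaced by $(y,S+1)$. By (4.3), $\phi(y,S+1)\le D+2(S+1)$.

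Let $(y_*,t_*)$ be the sum of the replacements of the last two kinds. By subadditivity of $\phi$, all the errors in (b), as well as $t_*$, are at most $Ck(s^{2/5}+S^{-1/2})$. ∎

Apply the lemma with $\zeta=e^{-3M}$.

*Lower bound on $X$.* If $X<-1$, there is a path with displacement $(0,M)$ and cost $X$. On the event of Lemma 6.1(b), part (a) of the lemma, subadditivity and (4.3) would give
$$X\ge\phi(y',M+k')-3\zeta M\ge-4\zeta M>-1.$$
Hence
$$P(X<-1)\le\zeta.\tag{6.3}$$

*Upper bound on $X$.* Keep the frame fixed. By the shape theorem of [15], $D(0,k)/k\to0$ almost surely as $k\to\infty$. So for some large $k$, the representation in Lemma 6.1(b) exists for a path with $|y|\le\zeta k$ and cost at most $\zeta k$. Multiply it by $(M-3)/k$. We obtain deterministic $a_i\ge0$ and $(y_*,t_*)$, with $0\le t_*\le\zeta M$, such that
$$\sum a_i(y_i,t_i)+(y_*,t_*)=(y',M-3+k'),\qquad|y'|,|k'|\le2\zeta M,$$
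$$\sum a_i\mu_i+\phi(y_*,t_*)\le2\zeta M.$$
By Carathéodory's theorem for cones, we may assume that at most $d+2$ of the $a_i$ are nonzero.

Consider the lattice displacement
$$(y^\circ,t^\circ)=(0,M)-\sum[a_i](y_i,t_i)=\sum\{a_i\}(y_i,t_i)+(y_*,t_*)+(-y',3-k').$$
Then $2\le t^\circ\le t_d$. Subadditivity, Lemma 6.1(a) and (4.3) give
$$\sum[a_i]\mu_i+\phi(y^\circ,t^\circ-1)\le1.\tag{6.4}$$
Since $\mu_i\ge-C$ and $\sum a_i\le M$, it follows that $\phi(y^\circ,t^\circ-1)\le CM$. By (4.3), $|y^\circ|\le CM$ as well. So (4.5) applies to $(y^\circ,t^\circ)$ with $s=1$ and $S=CM$.

Concatenate $[a_i]$ crossings with displacement $(y_i,t_i)$, for each $i$, and one with displacement $(y^\circ,t^\circ)$. By Lemma 6.1(a), (4.5) and (6.4),
$$P(X>2+C\lambda M^\kappa)\le2e^{-\lambda}+M\zeta+o(1).\tag{6.5}$$

For $\log2\le\lambda\le M$ and large $M$, (6.3) and (6.5) give
$$P(|X|>\lambda M^\chi)\le2\exp(-c\lambda M^{\chi-\kappa})+e^{-2M}\le2e^{-\lambda}.$$
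This proves (6.1), and so H($t$) holds for all $t\ge2$.

The constants were chosen in the following order. The integer $M$ depends only on $d$. It determines $\zeta$, then the $\epsilon$ of Lemma 6.1, then the $K$ of Proposition 5.1, and then $\chi$. Thus $\chi$ depends only on $d$. The number $A$ is chosen last, and depends on $x_0$ only through a lower bound on $\operatorname{dist}(x_0,\partial B_0)$.

*Proof of Theorem 2.* Take $x_0=u/t$. Then $(u,t)$ is 1-admissible, and H($t$) gives the theorem with $\alpha=\frac12(\frac12-\chi)$. ∎

## 7. The hydrodynamic limit

In this section constants may depend on $q$, $\psi_0$ and the macroscopic points considered. The symbol $\tau$ stands for $C\sqrt{n\log n}$.

*Proof of Theorem 3.* (a) Let $\Psi^n$ be the function $\Psi$ built from $\sigma^n(0)$. Since $G(v+z,s+|z|_1)\ge G(v,s)$, rounding to the lattice gives, for $s\ge d$,
$$n\psi\Big(\frac un,\frac{s-d}n\Big)-n\varepsilon_n-C\le\Psi^n(u,s)\le n\psi\Big(\frac un,\frac sn\Big)+n\varepsilon_n.$$
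By (2.2), $\psi$ is Lipschitz in $(x,t)$. So (a) follows from Theorem 1. For times $s\le\tau+d$, the lower bound comes instead from $\sigma^n_u(s)\ge\sigma^n_u(0)$.

(b) Put $u=[nx]$. We apply H with $\lambda=C\log n$, and take union bounds over the $O(n^d)$ seeds that can contribute to (3.1) according to (3.4). It suffices to obtain the unscaled error $n\varepsilon_n+Cn^\chi\log n$, since $\chi<\frac12-\alpha$.

Let $x_0$ be an interior characteristic velocity. The lower bound follows from the single seed $v=[n(x-tx_0)]$, because $g$ is positive and Lipschitz near $x_0$.

For the upper bound, suppose first that all characteristic velocities are interior. By upper semicontinuity, there are a compact $\mathcal K\subset\operatorname{int}B_0$ and $\delta>0$ such that
$$\psi_0(x-tz)+tg(z)\le\psi(x,t)-\delta\qquad(z\in B_0\setminus\mathcal K).$$
By (3.4), seeds with $(u-v)/(nt+\tau)\notin\mathcal K$ contribute at most $n(\psi(x,t)+\varepsilon_n)$ for large $n$. For the other seeds, $(u-v)/(nt)$ lies in a slightly larger compact subset of $\operatorname{int}B_0$. There H gives
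$$Z^v_u(nt)\le G(u-v,nt)+Cn^\chi\log n.$$
Now (3.1) and (2.2) give the upper bound.

Suppose next that $\psi_0$ is concave. By the optimality of $x_0$, some vector $p$ is a supergradient both of $\psi_0$ at $x-tx_0$ and of $g$ at $x_0$. Use
$$\ell_0(v,s)=sg(x_0)+p\cdot(v-sx_0)$$
in Section 4, and put $s=nt$. We claim that for each $v$, outside an event of probability $n^{-q-d-1}$,
$$Z_v(s)\le\ell_0(v,s)+Cn^\chi\log n.\tag{7.1}$$

If $G(v,s+\tau)\le\ell_0(v,s)$, this follows from (3.4). Otherwise $\Phi(v,s+\tau)\le C\tau$, and (4.1) shows that $(v+[sx_0],2s)$ is 4-admissible for large $n$. By concatenation,
$$Z_v(s)+Z'\le Z_{v+[sx_0]}(2s),$$
where $Z'$ is a copy of $Z_{[sx_0]}(s)$. Apply H to $Z'$ and to the right side, and use $G\le\ell_0$. This proves (7.1).

Finally, for every seed $v$,
$$n\psi_0(v/n)+\ell_0(u-v,nt)\le n\psi(x,t)+C.$$
So (3.1) and (7.1) give the upper bound. ∎

*Proof of the Corollary.* Since $g$ is even and concave, $0$ is a characteristic velocity for $\psi_0\equiv0$. Theorem 3(b) shows that, for large $t$, $|\sigma_0(t)-tg(0)|\le t^{1/2-\alpha}$ outside an event of probability $t^{-4}$. By (3.2), $E\sigma_0(t)^4\le Ct^4$ for $t\ge1$. So the exceptional event contributes at most $C$ to the second moment, and bounded $t$ are covered by enlarging $C$. ∎
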